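\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\DD}{\mathbb D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\M}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ker}{\operatorname{Ker}}
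\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\title{Liftings and moduli spaces of finite commutative group schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14L15, 14L05, 14D23}
\keywords{finite group schemes, liftings, local models, matrix factorizations, $p$-divisible groups}

\begin{abstract}
We show that all finite commutative group schemes over a field of characteristic $p$ lift to a given complete local ring with that residue field if and only if $p$ is a product of two non-units in the ring. The lifting can then be chosen so that all its torsion subgroups are flat, and in particular without raising the exponent. We also show that the moduli stack of group schemes modelled on a fixed finite abelian $p$-group is flat over $\ZZ_p$, normal and Cohen--Macaulay, by identifying its singularities with those of a product of schemes of matrix factorizations of $p$.
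\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Throughout, $p$ is a prime and $k$ is a field of characteristic $p$, not necessarily perfect. By a \emph{finite group} over a ring we mean a finite locally free commutative group scheme. When $k$ is perfect, $W$ is its ring of Witt vectors.

This paper concerns the deformation theory of finite groups in mixed characteristic. Oort and Mumford \cite{OM} considered two lifting problems for a finite group scheme over $k$: whether it lifts to a \emph{given} ring with residue field $k$, and whether it lifts to \emph{some} domain of characteristic zero. They answered the second positively for commutative group schemes. The first can have a negative answer, since $\alpha_p$ does not lift to $\ZZ_p$. Their theorem prescribes neither the ring nor the abelian group which appears in characteristic zero.

Our aim is to control both. We determine the complete local rings over which the first problem has a positive answer for all finite groups. Over these rings we lift a finite group $G$ together with all of its torsion subgroups $G[N]$. Thus a group killed by $N$ has a lifting killed by $N$.

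Liftings are well understood for groups of order $p$ \cite{TO}, for Raynaud's vector space schemes \cite{Ray}, and for truncated Barsotti--Tate groups, whose deformations are unobstructed by a theorem of Grothendieck \cite{Ill}. For perfect $k$, liftings to discrete valuation rings of ramification index at most $p-1$ can be constructed with the Honda systems of Fontaine and Conrad \cite{Fon,Con}; see also Norman \cite{Nor} for polarized abelian varieties. The classifications in \cite{Kis,Lau14} turn the problem into semilinear algebra over complete regular local rings with perfect residue field, and Madapusi and Mondal \cite{MM} classify finite groups over general $p$-adic bases. Our results assume nothing about ramification, regularity, the prime, or perfectness of $k$.

Call a finite group $\cG$ \emph{torsion-flat} if $\cG[N]$ is flat for every $N\geq 1$. For a finite group $G$ over $k$ and $j\geq 1$, the group $K_j=G[p^j]/G[p^{j-1}]$ is killed by $p$. Define $h_j(G)\geq 0$ by
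\[
p^{h_j(G)}=\text{the order of }\ \Ker\bigl(F\colon K_j\to K_j^{(p)}\bigr)\big/\Ima\bigl(V\colon K_j^{(p)}\to K_j\bigr),
\]
where $F$ and $V$ are Frobenius and Verschiebung. For example, $h_1(\alpha_p)=1$. These numbers govern the lifting problem.

\begin{theorem}\label{thm-lift}
Let $(R,\fm)$ be a complete noetherian local ring with residue field $k$.
\begin{enumerate}[(a)]
\item A finite group $G$ over $k$ has a torsion-flat lifting to $R$ if and only if, for each $j\geq 1$, there are square matrices $A,B$ of size $h_j(G)$ with entries in $\fm$ such that $AB=BA=pI$.
\item The following are equivalent:
\begin{enumerate}[(i)]
\item every finite group over $k$ has a torsion-flat lifting to $R$;
\item every finite group over $k$ lifts to $R$;
\item $\alpha_p$ lifts to $R$;
\item $p=ab$ for some $a,b\in\fm$.
\end{enumerate}
\end{enumerate}
\end{theorem}

For instance, over a perfect field every finite group lifts to $W[\sqrt p\,]$ with its exponent unchanged.

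The second result describes the corresponding moduli spaces. Let $\Gamma=\bigoplus_{j=1}^m(\ZZ/p^j)^{r_j}$. A finite group $\cG$ has \emph{type} $\Gamma$ if it has order $|\Gamma|$ and each $\cG[p^j]$ is locally free of order $|\Gamma[p^j]|$. Every finite group of $p$-power order over a field has a type. Let $\M_\Gamma$ be the stack over $\ZZ_p$ of finite groups of type $\Gamma$, and let $C_d$ be the $\ZZ_p$-scheme of pairs of $d\times d$ matrices with $AB=BA=pI$.

\begin{theorem}\label{thm-moduli}
Let $k$ be algebraically closed.
\begin{enumerate}[(a)]
\item The stack $\M_\Gamma$ is flat over $\ZZ_p$, normal and Cohen--Macaulay. At a point $G\in\M_\Gamma(k)$ it is smoothly equivalent to $C_{h_1(G)}\times\cdots\times C_{h_m(G)}$ at the origin.
\item The fibre $\M_\Gamma\otimes k$ is reduced and has $\prod_j(r_j+1)$ irreducible components, all normal and Cohen--Macaulay. They are the closures of the points $\underline{\Gamma'}\times\underline{\Gamma''}^{\,D}$ with $\Gamma'\oplus\Gamma''\simeq\Gamma$, where $D$ denotes Cartier duality.
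\end{enumerate}
\end{theorem}

For $\Gamma=\ZZ/p$, part (a) gives the equation $ab=p$ of Tate and Oort. For $\Gamma=(\ZZ/p^m)^r$ with $m\geq2$, the groups of type $\Gamma$ are the truncated Barsotti--Tate groups, all $h_j$ vanish, and (a) is Grothendieck's smoothness theorem. When $p\Gamma=0$, the statement is close to the known theory of $\Gamma_0(p)$-level structures \cite{dJ,Gor} and to \cite{MM}, and we claim little novelty there. The main case is that of cyclic factors of different orders.

For the proofs we embed $G$ in a $p$-divisible group $X$ and deform the chain of quotients $X/G[p^j]$, following the method of local models \cite{dJ,RZ}. The essential point is that the crystal of this chain is a projective object among chains of modules. It follows that every deformation of the chain of Lie algebras is realized (Proposition \ref{prop-lie}), and chains of Lie algebras are parametrized by a product of schemes $C_d$. The same linear algebra underlies the linked Grassmannians of Osserman \cite{Oss}, which Helm and Osserman \cite{HO} related to such products; see also \cite{HZ} for an interpretation by quiver representations.

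\section{Finite groups and their moduli spaces}
\subsection{Moduli spaces}
Put $n=|\Gamma|$. The structure constants of commutative and cocommutative Hopf algebras on a free module of rank $n$ form an affine scheme of finite type over $\ZZ_p$. The coordinate ring of $\cG[p^j]$ is a finitely presented module whose formation commutes with base change. Hence the groups of type $\Gamma$ are represented by a locally closed subscheme $H_\Gamma$, and
\[
\M_\Gamma=[H_\Gamma/\GL_n].
\]
Finite groups in characteristic zero are \'etale, so $\M_\Gamma\otimes\QQ_p$ is the classifying stack of $\Aut(\Gamma)$ and $H_\Gamma\otimes\QQ_p$ is smooth.

Let $k$ be algebraically closed. Two $\ZZ_p$-schemes of finite type are \emph{smoothly equivalent} at given $k$-points if, after base change to $W$, their complete local rings become isomorphic $W$-algebras upon adjoining finitely many formal variables to each. For $\M_\Gamma$ this notion refers to $H_\Gamma$.

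We will recognize flat torsion subgroups by the following form of Nakayama's lemma.

\begin{lemma}\label{lem-nak}
Let $Y\subseteq Y'$ be a closed immersion of finite schemes over a noetherian local ring. If $Y$ is flat and the closed fibres agree, then $Y=Y'$.
\end{lemma}
\begin{proof}
Let $J$ be the ideal of $Y$. By flatness, $0\to J\to\cO(Y')\to\cO(Y)\to0$ stays exact on the closed fibre. So $J/\fm J=0$ and $J=0$.
\end{proof}

In particular, a torsion-flat lifting of a group killed by $N$ is killed by $N$.

\subsection{$p$-divisible groups}\label{sec-facts}
We use the following known results. All Dieudonn\'e theory is covariant.

\begin{enumerate}[(F1)]
\item (Raynaud, see \cite[Th\'eor\`eme 3.1.1]{BBM}.) A finite group over a local ring is a closed subgroup of an abelian scheme. If its order is a power of $p$, it is therefore a closed subgroup of a $p$-divisible group. The quotient is again $p$-divisible.

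\item (Grothendieck--Messing, \cite[Chapter V, Theorem 1.6]{Mes}.) Let $R'\to R$ be a surjection of artinian local rings with residue field $k$, whose kernel has square zero and carries the trivial divided powers. A $p$-divisible group $X$ over $R$ determines a finite free $R'$-module $\DD(X)_{R'}$, which is an additive functor of $X$ compatible with base change. Its reduction $\DD(X)_R$ has a natural free quotient $\Lie X$, with kernel $\Fil X$. The functor
\[
X'\longmapsto\bigl(X=X'\otimes R,\ \Fil X'\subseteq\DD(X)_{R'}\bigr)
\]
is an equivalence from $p$-divisible groups over $R'$ to pairs consisting of a $p$-divisible group $X$ over $R$ and a direct summand of $\DD(X)_{R'}$ lifting $\Fil X$. In particular, a homomorphism has at most one lifting.

\item (See \cite[Chapter 4]{BBM}.) Let $k$ be perfect. The Dieudonn\'e functor $M$ is exact on finite groups of $p$-power order and on $p$-divisible groups, and a group of order $p^\ell$ has a module of length $\ell$. If $X$ is $p$-divisible, then $M(X)$ is free over $W$, and
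\[
\DD(X)_k=M(X)/pM(X),\qquad \Lie X=M(X)/VM(X).
\]
An isogeny $X\to Y$ with kernel $G$ gives a natural exact sequence $0\to M(X)\to M(Y)\to M(G)\to0$.

\item (\cite[Corollaire 4.8]{Ill}, \cite[Proposition 2.9]{RZ}.) For perfect $k$, the deformations of a $p$-divisible group are pro-represented by a power series ring over $W$. Given an isogeny, the pairs of deformations of its source and target to which it lifts form a closed formal subscheme.

\item (Gabber, see \cite[Section 6]{Lau13}.) Over a perfect ring $T$ of characteristic $p$, finite groups of $p$-power order are equivalent, compatibly with base change, to Dieudonn\'e modules $(M,F,V)$ in which $M$ is a finitely presented $W(T)$-module of projective dimension at most one, killed by a power of $p$.
\end{enumerate}

The numbers $h_j(G)$ do not change under field extensions. When $k$ is perfect and $N=M(K_j)$, we have
\begin{equation}\label{eq-h}
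h_j(G)=\dim N-\dim FN-\dim VN.
\end{equation}

\section{Schemes of matrix factorizations}
\subsection{Definition and singularities}
For a $\ZZ_p$-algebra $R$ we have
\[
C_d(R)=\{(A,B)\in \operatorname{Mat}_{d\times d}(R)^2\mid AB=BA=pI\}.
\]
The group $\GL_d\times\GL_d$ acts by $(U_1,U_2)\cdot(A,B)=(U_1AU_2^{-1},U_2BU_1^{-1})$. The generic fibre of $C_d$ is isomorphic to $\GL_d$. The special fibre is the variety of circular complexes of Strickland \cite{Str} and Mehta--Trivedi \cite{MT}, and $C_d$ is an open subscheme of a local model for $\GL_{2d}$. We need the following facts about it.

\begin{theorem}[\cite{Str,MT,Gor,HO,He}]\label{thm-C}
The scheme $C_d$ is flat over $\ZZ_p$ and Cohen--Macaulay. For algebraically closed $k$, the fibre $C_d\otimes k$ is reduced. Its irreducible components are the varieties
\[
C_{d,s}=\{(A,B)\mid AB=BA=0,\ \rk A\leq s,\ \rk B\leq d-s\},\qquad 0\leq s\leq d,
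\]
and they are normal and Cohen--Macaulay.
\end{theorem}

The generic rank of $A$ on $C_{d,s}$ is $s$. The next lemma is the usual removal of trivial summands from a matrix factorization.

\begin{lemma}\label{lem-split}
Let $y\in C_d(k)$ be a pair of matrices of ranks $r$ and $s$, and put $h=d-r-s$.
\begin{enumerate}[(a)]
\item Let $(R,\fm)$ be a local $\ZZ_p$-algebra with residue field $k$. Then $y$ lifts to $C_d(R)$ if and only if $C_h(R)$ contains a pair with entries in $\fm$.
\item If $k$ is algebraically closed, then $C_d$ at $y$ is smoothly equivalent to $C_h$ at the origin.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the open subscheme of $C_d$ on which the entry $a=A_{11}$ is invertible. Clearing the first column and the first row gives a unique expression
\[
A=U_1\diag(a,A_1)\,U_2^{-1},
\]
where $U_1$ and $U_2$ differ from the identity only in the off-diagonal entries of the first column and of the first row, respectively. The equations $AB=BA=pI$ then say exactly that
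\[
B=U_2\diag(pa^{-1},B_1)\,U_1^{-1}\quad\text{with }(A_1,B_1)\in C_{d-1}.
\]
So this open subscheme is isomorphic to $\mathbb G_m\times\mathbb A^{2d-2}\times C_{d-1}$. On $k$-points, passing to $(A_1,B_1)$ lowers $d$ and $r$ by one and preserves $s$. Hence it preserves $h$.

If $y\neq0$, we can move $y$ into this open subscheme by permuting rows and columns and, if necessary, exchanging $A$ and $B$. Both statements follow by induction on $d$, the case $y=0$ being trivial.
\end{proof}

\subsection{Chains of modules}
Fix $m\geq1$.

\begin{definition}
A \emph{chain} $T_\bullet$ in an additive category consists of objects $T_0,\dots,T_m$ and morphisms $f_j\colon T_{j-1}\to T_j$ and $g_j\colon T_j\to T_{j-1}$, for $1\leq j\leq m$, such that
\[
g_jf_j=p\quad\text{and}\quad f_jg_j=p.
\]
Morphisms of chains are required to commute with all $f_j$ and $g_j$.
\end{definition}

No relation involves two different indices $j$. So chains with all terms equal to $R^d$ are the $R$-points of the $m$-fold product $C_d^{\,m}$ over $\ZZ_p$.

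For $0\leq\mu\leq m$, let $P(\mu)$ be the chain of $R$-modules with all terms $R$ and
\[
(f_j,g_j)=\begin{cases}(p,1)&\text{if } j\leq\mu,\\ (1,p)&\text{if } j>\mu.\end{cases}
\]
A chain is \emph{standard} if it is isomorphic to a finite direct sum of chains $P(\mu)$.

\begin{lemma}\label{lem-standard}
Let $R$ be a local ring with residue field $k$.
\begin{enumerate}[(a)]
\item Standard chains are projective objects in the category of chains of $R$-modules.
\item A chain $E_\bullet$ of finite free $R$-modules is standard if $E_\bullet\otimes\bar k$ is standard.
\end{enumerate}
\end{lemma}
\begin{proof}
A morphism $P(\mu)\to T_\bullet$ is a family $t_j\in T_j$ satisfying
\[
t_{j-1}=g_jt_j,\quad f_jt_{j-1}=pt_j\quad(j\leq\mu),\qquad\quad t_j=f_jt_{j-1},\quad g_jt_j=pt_{j-1}\quad(j>\mu).
\]
In each pair the second equation follows from the first. Thus $\Hom(P(\mu),T_\bullet)=T_\mu$, which gives (a).

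For (b), put $\bar E=E\otimes k$. For each $\mu$ choose elements of $E_\mu$, say $n_\mu$ of them, whose images form a basis of
\[
\bar E_\mu/(f_\mu\bar E_{\mu-1}+g_{\mu+1}\bar E_{\mu+1}),
\]
where terms with an index out of range are omitted. They define a morphism $\varphi\colon\bigoplus_\mu P(\mu)^{n_\mu}\to E_\bullet$. For the chain $P(\nu)$, the displayed quotient has dimension one if $\mu=\nu$ and vanishes otherwise. So $n_\mu$ is the multiplicity of $P(\mu)$ in $E_\bullet\otimes\bar k$, and the terms of the source and the target of $\varphi$ have equal ranks.

The cokernel of $\varphi\otimes k$ is spanned by the images of its maps $f_j$ and $g_j$. Over $k$, every composite of $m+1$ such maps vanishes, because it contains some $f_jg_j$ or $g_jf_j$. So the cokernel is zero. By Nakayama's lemma $\varphi$ is surjective, and hence bijective.
\end{proof}

\section{Chains of isogenies and proof of the main results}
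Here we compare the deformations of a finite group with those of a chain of Lie algebras, passing through a chain of $p$-divisible groups.

\subsection{The chain of an embedding}\label{sec-chain}
Let $\cG$ be a torsion-flat finite group killed by $p^m$, embedded in a $p$-divisible group $\cX$. Put $\cX_j=\cX/\cG[p^j]$ and let $f_j\colon\cX_{j-1}\to\cX_j$ be the projection. Its kernel is killed by $p$, so there is a unique $g_j$ with $g_jf_j=p$. Since $f_j$ is an epimorphism, we also have $f_jg_j=p$. We call $\cX_\bullet$ the \emph{chain of the embedding} $\cG\subseteq\cX$. Its formation commutes with base change.

Until the end of Section \ref{sec-def}, fix a finite group $G$ over $k$ killed by $p^m$, and an embedding in a $p$-divisible group $X$ of dimension $d$. Let $X_\bullet$ be its chain.

\begin{lemma}\label{lem-lattice}
The chain $\DD(X_\bullet)_k\otimes\bar k$ is standard, and for $1\leq j\leq m$ we have
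\[
d-\rk\Lie(f_j)-\rk\Lie(g_j)=h_j(G).
\]
\end{lemma}
\begin{proof}
We may assume $k=\bar k$. Regard the modules $L_j=M(X_j)$ as lattices in $L_0[1/p]$, so that $f_j$ is the inclusion and $g_j$ is multiplication by $p$. By (F3), $L_m/L_0=M(G)$ and $L_j/L_0=M(G)[p^j]$. Hence
\[
L_j=L_m\cap p^{-j}L_0.
\]
Choose a $W$-basis $(e_i)$ of $L_0$ such that $(p^{-\mu_i}e_i)$ is a basis of $L_m$, where $0\leq\mu_i\leq m$. Then $(p^{-\min(j,\mu_i)}e_i)$ is a basis of $L_j$. These bases identify $L_\bullet$ with $\bigoplus_iP(\mu_i)$ as a chain of $W$-modules. Reducing modulo $p$ proves the first claim.

Let $N=L_j/L_{j-1}=M(K_j)$. The cokernel of $\Lie(f_j)\colon L_{j-1}/VL_{j-1}\to L_j/VL_j$ is $N/VN$. The image of $\Lie(g_j)$ is $(pL_j+VL_{j-1})/VL_{j-1}$, which $V^{-1}$ maps bijectively onto $(FL_j+L_{j-1})/L_{j-1}=FN$. So
\[
d-\rk\Lie(f_j)=\dim N-\dim VN,\qquad \rk\Lie(g_j)=\dim FN,
\]
and the second claim follows from \eqref{eq-h}.
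\end{proof}

A \emph{deformation} of $X_\bullet$ over an artinian local ring $R$ with residue field $k$ is a chain of $p$-divisible groups over $R$ together with an identification of its closed fibre with $X_\bullet$.

\begin{lemma}\label{lem-kernel}
Let $\cX_\bullet$ be a deformation of $X_\bullet$. Then $\cG=\Ker(f_m\cdots f_1)$ is a torsion-flat lifting of $G$, and $\cX_\bullet$ is the chain of the embedding $\cG\subseteq\cX_0$.
\end{lemma}
\begin{proof}
The relations show that $f_j$ and $g_j$ are epimorphisms of fppf sheaves and that $\Ker f_j$ is a closed subgroup of $\cX_{j-1}[p]$. They also show that $g_j$ restricts to an epimorphism $\cX_j[p]\to\Ker f_j$. This map has flat source and is faithfully flat on the closed fibre. By the fibrewise criterion of flatness, $\Ker f_j$ is flat over $R$.

Consequently $\cG_j=\Ker(f_j\cdots f_1)$ is a finite group lifting $G[p^j]$, and $\cX_j=\cX_0/\cG_j$. Since $g_1\cdots g_jf_j\cdots f_1=p^j$, we have $\cG_j\subseteq\cG[p^j]$. Lemma \ref{lem-nak} gives $\cG_j=\cG[p^j]$.
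\end{proof}

\subsection{Deformations of chains}\label{sec-def}
Let $R'\to R$ be a surjection of artinian local rings with residue field $k$. In the two proofs below we may assume, by induction, that its kernel has square zero.

\begin{prop}\label{prop-lie}
Let $\cX_\bullet$ be a deformation of $X_\bullet$ over $R$, and let $T_\bullet$ be a chain of finite free $R'$-modules lifting $\Lie\cX_\bullet$. Then $\cX_\bullet$ lifts to a chain $\cX'_\bullet$ over $R'$ such that $\Lie\cX'_\bullet\simeq T_\bullet$ as liftings of $\Lie\cX_\bullet$.
\end{prop}
\begin{proof}
By additivity, the modules $E_j=\DD(\cX_j)_{R'}$ form a chain. It is standard by Lemmas \ref{lem-lattice} and \ref{lem-standard}(b). By Lemma \ref{lem-standard}(a), the surjection $E_\bullet\to\Lie\cX_\bullet$ lifts to a morphism of chains $\varphi\colon E_\bullet\to T_\bullet$. Each $\varphi_j$ is surjective by Nakayama's lemma, so $\Ker\varphi_j$ is a direct summand of $E_j$ lifting $\Fil\cX_j$. By (F2), it defines a lifting $\cX'_j$ with Lie algebra $T_j$.

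The maps $f_j$ and $g_j$ respect these summands, so they lift. The relations $g_jf_j=p$ and $f_jg_j=p$ hold over $R'$ because liftings of homomorphisms are unique.
\end{proof}

The next statement belongs to the deformation theory of \cite{Ill}. We deduce it from (F1) and (F2).

\begin{prop}\label{prop-embed}
Let $\cG'$ be a finite group of $p$-power order over $R'$, and put $\cG=\cG'\otimes R$. Every closed embedding $\iota\colon\cG\to\cX$ in a $p$-divisible group over $R$ lifts to a closed embedding $\cG'\to\cX'$, for some lifting $\cX'$ of $\cX$.
\end{prop}
\begin{proof}
By (F1), $\cG'$ is the kernel of an isogeny $\pi'\colon Z'\to Y'$ of $p$-divisible groups over $R'$. Let $\pi\colon Z\to Y$ be its reduction to $R$. Let $Q$ be the quotient of $\cX\times Z$ by $\cG$, embedded by $z\mapsto(-\iota z,z)$. There are exact sequences of $p$-divisible groups
\[
0\to Z\xrightarrow{\,u\,}Q\to\cX/\cG\to0,\qquad 0\to\cX\to Q\xrightarrow{\,v\,}Y\to0,
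\]
with $vu=\pi$ and $u|_{\cG}=\iota$. The map $\DD(u)_{R'}$ is a split injection and $\DD(v)_{R'}$ is surjective, since this holds over $\bar k$ by (F3). Therefore
\[
N_1=\DD(u)(\Fil Z')\quad\text{and}\quad N_2=\DD(v)^{-1}(\Fil Y')
\]
are direct summands of $\DD(Q)_{R'}$. We have $N_1\subseteq N_2$ because $\pi$ lifts to $\pi'$.

Over $R$ there are inclusions $N_1\otimes R\subseteq\Fil Q\subseteq N_2\otimes R$ of direct summands of $\DD(Q)_R$. Lift the direct summand $\Fil Q/(N_1\otimes R)$ to a direct summand of the free module $N_2/N_1$. Its preimage is a lifting of $\Fil Q$ lying between $N_1$ and $N_2$. By (F2) it defines a lifting $Q'$ of $Q$, together with liftings $u'\colon Z'\to Q'$ and $v'\colon Q'\to Y'$, and $v'u'=\pi'$.

By the fibrewise criterion, $v'$ is faithfully flat on $p^i$-torsion for all $i$. So $\cX'=\Ker v'$ is a $p$-divisible group lifting $\cX$. The map $u'$ sends $\cG'$ to $\cX'$ and lifts $\iota$. It is a closed embedding on $\cG'$ by Nakayama's lemma.
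\end{proof}

\subsection{Ordinary groups}
In this subsection $k$ is algebraically closed. A finite group $G$ of $p$-power order over $k$ is \emph{ordinary} if it contains no copy of $\alpha_p$. The ordinary groups of type $\Gamma$ are the groups $\underline{\Gamma'}\times\underline{\Gamma''}^{\,D}$ with $\Gamma'\oplus\Gamma''\simeq\Gamma$. There are $\prod_j(r_j+1)$ of them.

Write $e(G)$ for the number of geometric points of $G$. It is lower semicontinuous in finite flat families. We have $e(G)e(G^D)\leq|G|$, with equality exactly when $G$ is ordinary. So being ordinary is an open condition. On the ordinary locus of $H_\Gamma\otimes k$ the product $e(G[p^j])\,e(G[p^j]^D)$ is constant, so each factor is locally constant. The numbers $e(G[p^j])$ determine $\Gamma'$, and hence $\Gamma''$. Thus each ordinary group of type $\Gamma$ gives an open $\GL_n$-orbit in $H_\Gamma\otimes k$.

\begin{lemma}\label{lem-ordinary}
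If $G\in\M_\Gamma(k)$ and $h_j(G)=0$ for all $j$, then $G$ lies in the closure of the ordinary locus of $\M_\Gamma\otimes k$.
\end{lemma}
\begin{proof}
Let $M=M(G)$. As a $W$-module it is isomorphic to $\bigoplus_j(W/p^j)^{r_j}$. Multiplication by $p^{j-1}$ identifies $M(K_j)$ with $S_j=M[p]\cap p^{j-1}M$. By \eqref{eq-h}, the periodic complex formed by $F$ and $V$ on $S_j$ is exact. The same is then true on $N_j=S_j/S_{j+1}$.

Choose $\gamma_j\in\GL(N_j)$ taking $FN_j$ to a complement of $VN_j$. Then $N_j=\gamma_jFN_j\oplus VN_j$. The operator $\gamma_jF$ is bijective on the first summand and zero on the second, while $V\gamma_j^{-1}$ is zero on the first and bijective on the second. Since $N_j$ is identified with the socle of $(W/p^j)^{r_j}$, there is $\gamma\in\Aut_W(M)$ inducing all $\gamma_j$. The $p$-torsion of the Dieudonn\'e module $(M,\gamma F,V\gamma^{-1})$ is filtered by ordinary modules. So this module defines an ordinary group.

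Let $q(t)$ be the determinant of $(1-t)+t\gamma$ on $M/pM$, and let $T$ be the perfection of $k[t,q(t)^{-1}]$. Writing $[t]$ for the Teichm\"uller lift, put $\gamma_t=(1-[t])+[t]\gamma$. This endomorphism of $M\otimes_WW(T)$ is bijective modulo $p$, hence surjective, hence bijective. By (F5), the Dieudonn\'e module
\[
\bigl(M\otimes_WW(T),\ \gamma_tF,\ V\gamma_t^{-1}\bigr)
\]
defines a finite group $\cG$ over $T$. All its geometric fibres have type $\Gamma$. As $T$ is reduced, $\cG$ has type $\Gamma$. The fibre at $t=1$ is ordinary and $\Spec T$ is irreducible, so the generic fibre is ordinary. The fibre at $t=0$ is $G$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm-lift}]
The prime-to-$p$ part of $G$ is \'etale. It lifts uniquely to $R$, and the lifting is torsion-flat. So for (a) we may assume that $G$ is killed by $p^m$.

Suppose that $\cG$ is a torsion-flat lifting. Embed it in a $p$-divisible group over $R$ by (F1), and let $\cX_\bullet$ be the chain of the embedding. The modules $\varprojlim_i\Lie(\cX_j\otimes R/\fm^i)$ are free of some rank $d$. After choosing bases, each pair $(\Lie(f_j),\Lie(g_j))$ is a point of $C_d(R)$. Lemmas \ref{lem-lattice} and \ref{lem-split}(a) give the required matrices of size $h_j(G)$.

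Conversely, suppose that these matrices exist. Embed $G$ in a $p$-divisible group $X$ of dimension $d$, and choose bases of the spaces $\Lie X_j$. This gives a $k$-point of $C_d^{\,m}$. By Lemmas \ref{lem-lattice} and \ref{lem-split}(a), each of its $m$ coordinates lifts to $C_d(R)$. So $\Lie X_\bullet$ lifts to a chain $T_\bullet$ of free $R$-modules.

Applying Proposition \ref{prop-lie} repeatedly, we obtain compatible deformations of $X_\bullet$ over the rings $R/\fm^i$, with Lie algebras $T_\bullet\otimes R/\fm^i$. Lemma \ref{lem-kernel} turns them into compatible torsion-flat liftings $\cG^{(i)}$ of $G$. The inverse limit of their Hopf algebras defines a finite group $\cG$ over $R$. In the same way the groups $\cG^{(i)}[p^j]$ define a flat closed subgroup of $\cG[p^j]$, which equals $\cG[p^j]$ by Lemma \ref{lem-nak}. This proves (a).

In (b), the implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii) are trivial. A group of order $p$ is killed by $p$ \cite{TO}, so any lifting of $\alpha_p$ is torsion-flat. Since $h_1(\alpha_p)=1$, part (a) gives (iii)$\Rightarrow$(iv), which is also part of the classification in \cite{TO}. Finally, if $p=ab$ with $a,b\in\fm$, then $A=aI$ and $B=bI$ satisfy the condition of (a) in every size. So (iv)$\Rightarrow$(i).
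\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-moduli}]
The assertions may be checked on $H=H_\Gamma\otimes W$. Let $x\in H(k)$ correspond to a group $G$ with a basis of its Hopf algebra. Choose an embedding $G\subseteq X$ with $\dim X=d$, and bases of the spaces $\Lie X_j$. These give a $k$-point $y$ of $C_d^{\,m}\otimes W$. Let $\widehat\cO_x$ and $\widehat\cO_y$ be the complete local rings at $x$ and $y$.

For an artinian local $W$-algebra $R$ with residue field $k$, let $\mathcal D(R)$ be the set of isomorphism classes of deformations $\cX_\bullet$ of $X_\bullet$ equipped with liftings of the chosen bases, both for the modules $\Lie\cX_j$ and for the Hopf algebra of $\cG=\Ker(f_m\cdots f_1)$. By (F4), $\mathcal D$ is pro-represented by a complete noetherian local $W$-algebra $S$; the bases only contribute formal variables. By Lemma \ref{lem-kernel}, $\cG$ has type $\Gamma$. Taking its structure constants, and taking the matrices of $\Lie(f_j)$ and $\Lie(g_j)$, we obtain homomorphisms
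\[
\widehat\cO_x\longrightarrow S\longleftarrow\widehat\cO_y .
\]

The second is formally smooth by Proposition \ref{prop-lie}. The first is formally smooth as well. Indeed, take a point of $\mathcal D(R)$ and a lifting $\cG'$ of $\cG$ of type $\Gamma$, with a lifted basis, along a surjection $R'\to R$. Proposition \ref{prop-embed} lifts the embedding $\cG\subseteq\cX_0$ to an embedding of $\cG'$. By Lemma \ref{lem-kernel}, the chain of the latter lifts $\cX_\bullet$, and the bases of the Lie algebras can be lifted arbitrarily. By \cite[Proposition 2.5]{Sch} we conclude that
\begin{equation}\label{eq-S}
\widehat\cO_x[[s_1,\dots,s_a]]\simeq S\simeq\widehat\cO_y[[t_1,\dots,t_b]]
\end{equation}
for some $a$ and $b$. Together with Lemmas \ref{lem-lattice} and \ref{lem-split}(b), this gives the smooth equivalence in (a).

By Theorem \ref{thm-C}, the scheme $C_d^{\,m}\otimes W$ is flat over $W$ and Cohen--Macaulay, with reduced special fibre. Our schemes are excellent, so \eqref{eq-S} transfers these properties to $H$ at every closed point of its special fibre, and hence along the whole special fibre. The generic fibre of $H$ is smooth. So $H$ is flat and Cohen--Macaulay. Since $H\otimes k$ is reduced, $H$ is regular in codimension one, and it is normal by Serre's criterion. This proves (a).

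The smooth points of the reduced scheme $H\otimes k$ are dense. The origin of $C_h\otimes k$ is singular when $h>0$, so by (a) all $h_j$ vanish at a smooth point. By Lemma \ref{lem-ordinary}, the ordinary locus is dense. It is a disjoint union of $\prod_j(r_j+1)$ open orbits of the connected group $\GL_n$. Their closures are therefore the irreducible components.

It remains to study a component at a point $x$. The components of $C_d^{\,m}\otimes k$ are the products $C_{d,\sigma_1}\times\cdots\times C_{d,\sigma_m}$. They are normal and Cohen--Macaulay, and in particular analytically irreducible. By \eqref{eq-S}, those through $y$ correspond bijectively to the minimal primes of $S/pS$, and so to the minimal primes $\mathfrak q$ of $\widehat\cO_x/p$. Moreover, each branch $(\widehat\cO_x/p)/\mathfrak q$ is normal and Cohen--Macaulay.

We claim that distinct branches at $x$ lie on distinct components of $H\otimes k$. Let $\cG$ be the universal group over $H$ and put $\cK_j=\cG[p^j]/\cG[p^{j-1}]$. Over $S$ we have $\cK_j=\Ker f_j$, so the conormal module of its identity section is the cokernel of the transpose of $\Lie(f_j)$. At the generic point of the branch indexed by $(\sigma_1,\dots,\sigma_m)$, it follows that
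\[
\dim\Lie\cK_j=d-\sigma_j\qquad(1\leq j\leq m).
\]
This point maps to the generic point of a component of $H\otimes k$, and that component determines the left-hand side. The claim follows.

Thus the complete local ring at $x$ of a component, which is reduced by excellence, consists of a single branch. It is therefore normal and Cohen--Macaulay. This proves (b).
\end{proof}

\begin{rmk}
The embedding $G\subseteq X$ in the proof of Theorem \ref{thm-lift} is arbitrary. So if $p=ab$ with $a,b\in\fm$, then every isogeny of $p$-divisible groups over $k$ lifts to an isogeny over $R$ with torsion-flat kernel.
\end{rmk}

\begin{rmk}
Part (a) of Theorem \ref{thm-lift} also has content when $p$ is not a product of two non-units. Let $k$ be perfect and let $R=W[[a,b,c,d]]/(ad-bc-p)$, in which $p$ is a prime element. Then $G$ has a torsion-flat lifting if all $h_j(G)$ are even, and has none if some $h_j(G)$ equals $1$.

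For such rings the theorem does not decide whether an individual group has a lifting which fails to be torsion-flat. This distinction disappears when $R$ is a discrete valuation ring with uniformizer $p>2$, because every finite group over $R$ is then torsion-flat \cite[Corollaire 3.3.6]{Ray}. In that case $G$ lifts if and only if all $h_j(G)$ vanish; for perfect $k$, liftability can also be read off from \cite{Fon}.
\end{rmk}

\end{document}
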